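# Separation of Variables. The Nonlinear Schrödinger Equation in Finite Volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** A unitary separation of variables (SoV) is constructed for the repulsive quantum nonlinear Schrödinger equation on a circle, for every length $V$ and every coupling $c>0$. Sklyanin's operators $B(u)$ are proved to be essentially self-adjoint, with simple joint spectrum. Their infinitely many zeros are distributed in the vacuum as Dyson's Brownian motion started from the lattice $(2\pi/V)\mathbb Z$ and observed at time $c/V$. The Fock space is the whole $L^2$ space of this determinantal process, and the eigenvectors become infinite products of solutions of one difference equation. The Gaussian measure of the infinite volume theory is recovered as $V\to\infty$.

**Contents**

1. Introduction
2. Nonlinear Schrödinger equation
3. Dyson's Brownian motion
4. The function $b(u)$
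5. Completeness
6. Separation of variables
7. Infinite volume limit
8. Discussion

## 1. Introduction

To separate variables in a quantum integrable model is to realize its states as functions in such a way that the eigenvectors are products of functions of one variable. The main thesis of Sklyanin's review [1] is that there is a general way to do this. The poles of the Baker–Akhiezer function should be quantized as the zeros $x_j$ of a commuting family of operators $B(u)$. A complete realization of this idea has to include the spectral measure of the $x_j$ and the unitarity of the passage to the $x$-representation.

Much of the program has been carried out since 1995. The models treated include:

- the Toda chain, with a proof of unitarity [2];
- the noncompact $SL(2,\mathbb R)$ and $SL(2,\mathbb C)$ magnets, also with proofs of unitarity [3];
- the $GL(N)$ magnets [4];
- the trigonometric Calogero–Moser model with any number of particles [5];
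- the lattice sinh-Gordon model [6].

All of them have finitely many degrees of freedom. For the nonlinear Schrödinger equation (NLS) on the whole line, Sklyanin [7] found a continual analog of SoV, in which the zeros merge into a Gaussian field. On a circle the zeros stay discrete, and there are infinitely many of them. Section 5 of [1] gives the operator $B(u)$ and the separated equation for this case, but leaves the construction unjustified because of the infinite number of variables. Lukyanov [8] proposed a formal measure for the sinh-Gordon model in finite volume. To our knowledge, no unitary SoV has been established for an interacting continuous model in finite volume.

The aim of this paper is to establish it for NLS. We construct a unitary map from the Fock space onto $L^2(\mathbf P)$, where $\mathbf P$ is a probability measure on sequences $\dots<x_{-1}<x_0<x_1<\dots$. The map turns $B(u)$ into multiplication by an entire function with zeros $x_j$, and each Bethe vector into a normalized product $\prod_jQ(x_j)$. As a point process, $\mathbf P$ is the limit as $N\to\infty$ of

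$$
\mathrm{const}\prod_{-N\le j<k\le N}(x_k-x_j)\sinh\frac{\pi(x_k-x_j)}{c}\ \prod_{|j|\le N} e^{-Vx_j^2/2c}\,dx_j . \tag{1.1}
$$

This process was introduced by Johansson [9] in random matrix theory; see also [10]. The full statement is Theorem 1 in Section 6.

The algebraic input, collected in Section 2, is known. The new steps are the identification of the vacuum moments of $B(u)$ with moments under $\mathbf P$ (Sections 3 and 4) and a density theorem (Section 5), which yields both unitarity and self-adjointness.

## 2. Nonlinear Schrödinger equation

### 2.1 Basic definitions

Fix $c>0$ and $V>0$. Let $\mathcal F=\bigoplus_M\mathcal F_M$ be the bosonic Fock space over $L^2[0,V]$, with vacuum $|0\rangle$ and fields $\Psi(y),\Psi^*(y)$. Let $\mathcal F_{\rm fin}$ be the algebraic sum of the $M$-particle spaces $\mathcal F_M$. The Hamiltonian, with periodic boundary conditions, and the monodromy matrix are

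$$
H=\int_0^V(\Psi_y^*\Psi_y+c\,\Psi^*\Psi^*\Psi\Psi)\,dy,\qquad
L(u)=\ :\!\mathrm{Pexp}\int_0^V\begin{pmatrix}-iu/2&\sqrt c\,\Psi^*(y)\\ \sqrt c\,\Psi(y)&iu/2\end{pmatrix}dy\!:\,,
$$

where larger $y$ stand to the left.

We use the following standard facts [11, 12]. The entries $L_{\alpha\beta}(u):\mathcal F_M\to\mathcal F_{M+\beta-\alpha}$ are bounded and entire in $u$. On $\mathcal F_{\rm fin}$ they satisfy $L_{11}(u)^*=L_{22}(\bar u)$, $L_{12}(u)^*=L_{21}(\bar u)$ and

$$
R(u-v)\,L^{(1)}(u)L^{(2)}(v)=L^{(2)}(v)L^{(1)}(u)\,R(u-v),\qquad R(u)=1-\frac{ic}{u}\,\Pi , \tag{2.1}
$$

where $\Pi$ is the permutation in $\mathbb C^2\otimes\mathbb C^2$. The vacuum is annihilated by $L_{21}(u)$. It is an eigenvector of $L_{11}(u)$ and $L_{22}(u)$ with eigenvalues $e^{-iuV/2}$ and $e^{iuV/2}$. The integrals of motion are generated by $t(u)=\operatorname{tr}L(u)$.

Call a monic polynomial $Q(u)=\prod_{\alpha=1}^M(u-k_\alpha)$ *admissible* if

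$$
\tau(u)Q(u)=e^{-iuV/2}Q(u+ic)+e^{iuV/2}Q(u-ic) \tag{2.2}
$$

for some entire function $\tau$.

The zeros of an admissible $Q$ are real and simple, by a familiar argument. At a zero $k$ with the largest imaginary part we have $Q(k+ic)\ne0$ and $|Q(k+ic)|\ge|Q(k-ic)|$, so (2.2) gives $\operatorname{Im}k\le0$. In the same way the smallest imaginary part is nonnegative. For real $u$ the right side of (2.2) then equals $2|Q(u+ic)|\cos\theta(u)$ with $\theta'<0$, so its real zeros are simple.

Admissible polynomials thus correspond to the solutions of the Lieb–Liniger equations with distinct real roots. The vectors

$$
\Phi_Q=L_{12}(k_1)\cdots L_{12}(k_M)|0\rangle
$$

are the Lieb–Liniger eigenfunctions of $H$, and $t(u)\Phi_Q=\tau(u)\Phi_Q$ [11, 12]. By the theorem of Dorlas [13], they form an orthogonal basis of $\mathcal F$.

### 2.2 The operator $B(u)$

The normalization $(1,i)$ of the Baker–Akhiezer function leads [1] to

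$$
B(u)=-iL_{11}(u)+L_{12}(u)+L_{21}(u)+iL_{22}(u),\qquad B(u)^*=B(\bar u)\ \text{ on }\mathcal F_{\rm fin}.
$$

This is an entry of the conjugated matrix

$$
\begin{pmatrix}1&i\\0&1\end{pmatrix}L(u)\begin{pmatrix}1&-i\\0&1\end{pmatrix}=\begin{pmatrix}A(u)&B(u)\\L_{21}(u)&D(u)\end{pmatrix}.
$$

The new matrix satisfies (2.1), has trace $t(u)$, and has the same vacuum eigenvalues as $L(u)$. Hence the $B(u)$ commute, and the algebraic Bethe ansatz applies to the vectors $|\vec v\rangle=B(v_1)\cdots B(v_m)|0\rangle$. Put

$$
f(u,v)=1+\frac{ic}{u-v}.
$$

For distinct $v_\beta$ the usual formulas read

$$
\begin{aligned}
A(u)|\vec v\rangle&=e^{-iuV/2}\prod_\beta f(u,v_\beta)\,|\vec v\rangle-B(u)\sum_\beta\frac{ic\,e^{-iv_\beta V/2}}{u-v_\beta}\prod_{\gamma\ne\beta}f(v_\beta,v_\gamma)\,|\vec v\setminus v_\beta\rangle,\\
D(u)|\vec v\rangle&=e^{iuV/2}\prod_\beta f(v_\beta,u)\,|\vec v\rangle+B(u)\sum_\beta\frac{ic\,e^{iv_\beta V/2}}{u-v_\beta}\prod_{\gamma\ne\beta}f(v_\gamma,v_\beta)\,|\vec v\setminus v_\beta\rangle .
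\end{aligned}\tag{2.3}
$$

Belliard and Slavnov [14, Section 4] expanded $|\vec v\rangle$ in ordinary Bethe vectors, using only (2.1) and the vacuum. (Their constant $c$ is our $-ic$.) We need two consequences. First, the vacuum term of their expansion is

$$
\langle0|B(u_1)\cdots B(u_m)|0\rangle=\mathcal M(\vec u):=\sum_{\varepsilon\in\{\pm1\}^m}\ \prod_\alpha i\varepsilon_\alpha e^{i\varepsilon_\alpha u_\alpha V/2}\prod_{\varepsilon_\alpha=-1,\ \varepsilon_\beta=1}f(u_\alpha,u_\beta). \tag{2.4}
$$

The function $\mathcal M$ is entire, so coinciding arguments are allowed. Second, as proved there, the lower terms cancel on solutions of the Bethe equations:

$$
B(k_1)\cdots B(k_M)|0\rangle=\Phi_Q\qquad\text{for admissible }Q. \tag{2.5}
$$

## 3. Dyson's Brownian motion

We look for a random entire function with the moments (2.4). Throughout,

$$
a=\frac{2\pi}{V},\qquad S=\frac cV,\qquad \xi_j=x_j-aj .
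$$

### 3.1 Finite number of particles

It is convenient to start from non-colliding Brownian motions on a circle [15]. Let $n=2N+1$ and $\ell=na$. The alcove

$$
W=\{x_{-N}<\dots<x_N<x_{-N}+\ell\}
$$

contains the point $x^0=(aj)_{|j|\le N}$. It is a fundamental domain for the reflection group $\mathcal W$ generated by the permutations and the translations by $\ell r$, where $r\in\mathbb Z^n$ and $\sum r_j=0$.

For any number $m$ of variables put

$$
h_m(x)=\prod_{j<k}\sin\frac{\pi(x_k-x_j)}{\ell},\qquad \omega_m=\frac{\pi^2m(m^2-1)}{6\ell^2}.
$$

Up to a constant, $h_m$ is the determinant of the exponentials $e^{2\pi ikx_j/\ell}$, $k=-\frac{m-1}2,\dots,\frac{m-1}2$. Therefore $\frac12\Delta h_m=-\omega_mh_m$. The function $h_n$ is positive in $W$ and anti-invariant under $\mathcal W$.

Let $p$ be the centered Gaussian density with variance $S$ in each coordinate. By the reflection principle, the Dirichlet heat kernel of $W$ is

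$$
\sum_{w\in\mathcal W}\operatorname{sgn}(w)\,p(wx-x^0)=p(x-x^0)\,\rho(x).
$$

Here $\rho(x)$ is the probability that the Brownian bridge from $x^0$ to $x$ of duration $S$ stays in $W$. Define on $W$ the measure

$$
\mathbf P_n(dx)=e^{S\omega_n}\frac{h_n(x)}{h_n(x^0)}\,\rho(x)\,p(x-x^0)\,dx . \tag{3.1}
$$

For a bounded $\mathcal W$-invariant function $F$, unfolding the sum gives

$$
\mathbf E_nF=\frac{e^{S\omega_n}}{h_n(x^0)}\int_{\mathbb R^n}F(x)h_n(x)\,p(x-x^0)\,dx . \tag{3.2}
$$

Taking $F=1$ shows that $\mathbf P_n$ is a probability measure. It is invariant under cyclic shifts of the $\xi_j$ and under $\xi_j\mapsto-\xi_{-j}$. Thus all the $\xi_j$ have the same law, with mean zero.

The function $h_n$ is log-concave in $W$. So is $\rho$. Indeed, the bridge is a straight line plus a Gaussian path independent of $x$. The condition of staying in $W$ is jointly convex in $x$ and this path, and Gaussian measures are log-concave [16].

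The law of $\xi$ is therefore $p(\xi)d\xi$ times a log-concave function. By Caffarelli's theorem [17], such a measure is the image of $p(\xi)d\xi$ under a 1-Lipschitz map. The Maurey–Pisier inequality [18] states that $\mathbf Ee^{G-\mathbf EG}\le\mathbf Ee^{\pi^2S|\nabla G|^2/8}$ for real Lipschitz $G$ under $p(\xi)d\xi$. Combining the two results, we get

$$
\mathbf E_n\,e^{F-\mathbf E_nF}\le\mathbf E_n\,e^{2S|\nabla F|^2} \tag{3.3}
$$

for every real $C^1$ function $F(\xi)$ with bounded gradient. For linear $F$ this gives

$$
\mathbf P_n\Big(\sum\lambda_j\xi_j>r\Big)\le\exp\Big(-\frac{r^2}{8S\sum\lambda_j^2}\Big),\qquad \lambda_j\in\mathbb R,\ r>0. \tag{3.4}
$$

Next we find the correlation functions. Since $n$ is odd, $h_n$ is $\ell$-periodic in each variable. By (3.2), the unordered points $x_j \bmod \ell$ have a density proportional to

$$
\det\big[e^{i\kappa x_j}\big]_{\kappa,j}\ \det\Big[\sum_{r\in\mathbb Z}e^{-(x_j-ak-r\ell)^2/2S}\Big]_{k,j},
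$$

where $\kappa$ runs over the $n$ points of $(2\pi/\ell)\mathbb Z$ in $(-V/2,V/2)$. A discrete Fourier transform in $k$, followed by Poisson summation, replaces the functions in the second determinant by

$$
\psi_\kappa(x)=\sum_{r\in\mathbb Z}e^{-i(\kappa+rV)x-S(\kappa+rV)^2/2},\qquad
\int_0^\ell\psi_\kappa(x)e^{i\kappa'x}dx=\ell\,e^{-S\kappa^2/2}\delta_{\kappa\kappa'} .
$$

This is a biorthogonal ensemble [19]. It is determinantal, with kernel $\ell^{-1}\sum_\kappa e^{S\kappa^2/2}\psi_\kappa(x)e^{i\kappa y}$. As $n\to\infty$ this Riemann sum converges locally uniformly to

$$
\mathcal K(x,y)=\frac1{2\pi}\int_{-V/2}^{V/2}e^{i\kappa(y-x)}\sum_{r\in\mathbb Z}e^{-irVx-cr(\kappa+rV/2)}\,d\kappa . \tag{3.5}
$$

Termwise integration turns (3.5) into the kernel of [9, eq. (2.23)], with spacing $a$, time $S$ and $d=cV/2\pi$. It is obtained there as the limit of Dyson's model on the line started from equidistant points, whose density is (1.1).

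### 3.2 Infinite number of particles

Extend $\xi$ periodically to all $j\in\mathbb Z$. By (3.4), the measures $\mathbf P_n$ on $\mathbb R^{\mathbb Z}$ are tight. Let $\mathbf P$ be a limit point, with expectation $\mathbf E$. Under $\mathbf P$ the sequence $\xi$ is stationary and centered, and $x_j\le x_{j+1}$. The inequalities (3.3) and (3.4) pass to the limit for functions of finitely many variables.

By (3.4), the probability that some $x_j$ with $|j|>J$ lies in a given bounded set tends to zero as $J\to\infty$, uniformly in $n$. So the point processes $\sum\delta_{x_j}$ converge as well. The limit is determinantal with kernel (3.5). In particular, the $x_j$ are almost surely distinct.

The Borel–Cantelli lemma and (3.4) give, almost surely,

$$
\xi_j=O(\log|j|),\qquad \sum_{j=1}^J\xi_{\pm j}=O(J^{2/3}). \tag{3.6}
$$

A shift of the labels would violate the second condition. The labelling is thus a measurable function of the point configuration. It follows that $\mathbf P$ is determined by (3.5), and that the whole sequence $\mathbf P_n$ converges. We regard $\mathbf P$ as a measure on the set $\mathcal X$ of increasing sequences satisfying (3.6).

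## 4. The function $b(u)$

For $x\in\mathcal X$ put

$$
b(u)=V(x_0-u)\prod_{j\ne0}\frac{x_j-u}{aj}=-2\sin\frac{uV}2\ \prod_{j}\Big(1+\frac{\xi_j}{aj-u}\Big). \tag{4.1}
$$

Infinite sums and products over $j$ are understood as limits over $|j|\le J$. By (3.6) and summation by parts, the first product converges locally uniformly. The result is an entire function with simple zeros $x_j$, and $\overline{b(u)}=b(\bar u)$. It has finite order, since it differs from the canonical product of genus one by a factor $e^{\alpha+\beta u}$.

### 4.1 Moments

The counterpart of $b$ on the circle is

$$
b_n(u)=-2\sin\frac{uV}{2}\prod_{|j|\le N}\frac{\sin(\pi(u-x_j)/\ell)}{\sin(\pi(u-aj)/\ell)}=\mathrm{const}\prod_{|j|\le N}\sin\frac{\pi(u-x_j)}\ell .
$$

It is $\mathcal W$-invariant. We compute its moments by a circular version of the known duality for characteristic polynomials of Gaussian matrices with a source [20].

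The trigonometric polynomial $G(x,\vec u)=h_n(x)h_m(\vec u)\prod_{\alpha=1}^m b_n(u_\alpha)$ is a constant multiple of $h_{n+m}(x,\vec u)$. Hence

$$
e^{S\Delta_x/2}G=e^{-S\omega_{n+m}}e^{-S\Delta_u/2}G .
$$

Setting $x=x^0$ and using (3.2), we obtain

$$
h_m(\vec u)\,\mathbf E_n\prod_\alpha b_n(u_\alpha)=e^{S(\omega_n-\omega_{n+m})}\,e^{-S\Delta_u/2}\Big[h_m(\vec u)\prod_\alpha\Big(-2\sin\frac{u_\alpha V}2\Big)\Big].
$$

Expand $-2\sin(uV/2)=\sum_{\varepsilon=\pm1}i\varepsilon e^{i\varepsilon uV/2}$. Since $SV=c$,

$$
e^{-S\Delta_u/2}\big[h_m(\vec u)e^{iV\varepsilon\cdot\vec u/2}\big]=e^{S\omega_m+SmV^2/8}\,e^{iV\varepsilon\cdot\vec u/2}\,h_m(\vec u-ic\varepsilon/2).
$$

Also $\omega_{n+m}-\omega_n-\omega_m=\frac{V^2}8(m+m^2/n)$. Therefore

$$
\mathbf E_n\prod_\alpha b_n(u_\alpha)=e^{-cVm^2/8n}\sum_\varepsilon\prod_\alpha i\varepsilon_\alpha e^{i\varepsilon_\alpha u_\alpha V/2}\ \frac{h_m(\vec u-ic\varepsilon/2)}{h_m(\vec u)} . \tag{4.2}
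$$

As $n\to\infty$, the last ratio tends to the product of the factors $f(u_\alpha,u_\beta)$ in (2.4). So (4.2) tends to $\mathcal M(\vec u)$, locally uniformly off the diagonals. By the maximum principle it does so everywhere. In particular, $\mathbf E_n|b_n(u)|^{2k}$ is bounded in $n$ for all $u$ and $k$.

It remains to check that $b_n\to b$ in law, jointly at finitely many points. For fixed $u$, large $J$ and $J<|j|\le N$, the $j$-th ratio of sines in $b_n$ is

$$
1+\theta_j=\cos\frac{\pi\xi_j}\ell-\cot\frac{\pi(u-aj)}\ell\,\sin\frac{\pi\xi_j}\ell .
$$

Uniformly in $n$, we have $\theta_j=O(|\xi_j/j|)$ and $\theta_j=\lambda_j\xi_j+O(\xi_j^2/j^2)$, with nonrandom $\lambda_j=O(1/|j|)$. By (3.4), the sums $\sum_{|j|>J}\theta_j$ and $\sum_{|j|>J}|\theta_j|^2$ tend to zero in probability as $J\to\infty$, uniformly in $n$. So the product over $|j|>J$ tends to $1$ in the same sense.

The remaining factors involve finitely many $x_j$ and converge in law to the corresponding part of (4.1). This proves convergence in law, and the bounded moments give uniform integrability. We arrive at the following identity.

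**Proposition 1.** *Each $b(u)$ has moments of all orders. For all $u_1,\dots,u_m\in\mathbb C$,*

$$
\mathbf E\,b(u_1)\cdots b(u_m)=\langle0|B(u_1)\cdots B(u_m)|0\rangle .
$$

### 4.2 Exponential estimate

From now on $R$ denotes $\operatorname{Im}z$. For $R>0$ write

$$
b(z)=-ie^{-izV/2}e^{Y(z)},\qquad Y(z)=\log(1-e^{izV})+\sum_j\big[\log(z-x_j)-\log(z-aj)\big], \tag{4.3}
$$

with principal logarithms. Define $q(\nu)=\nu/a-j-\frac12$ for $x_j\le\nu<x_{j+1}$. Then

$$
dq=\frac{d\nu}a-\sum_j\delta_{x_j},\qquad Y(z)=-\int_{-\infty}^{\infty}\frac{q(\nu)\,d\nu}{z-\nu}. \tag{4.4}
$$

In this improper integral, the sawtooth function corresponding to $\xi=0$ gives the first term of $Y$, and each displacement gives one term of the sum.

Fix $R_0,V_0>0$, and let $R\ge R_0$, $V\ge V_0$. In this subsection $C$ denotes constants depending only on $c,R_0,V_0$. Note that $a$ and $S$ are bounded and that $S/a=c/2\pi$. Let $\Lambda_J$ be the sum in (4.3) over $|j|\le J$, and let $g(\nu)=|z-\nu|^{-2}$.

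*The mean.* The $\xi_j$ are centered and identically distributed, and $\mathbf E\xi_0^2\le CS$. Taylor's formula gives

$$
|\mathbf E\Lambda_J|\le\tfrac12\,\mathbf E\xi_0^2\ \sup_s\sum_jg(aj+s)\le CS\Big(\frac1{R^2}+\frac\pi{aR}\Big)\le\frac CR .
$$

Also $|\log(1-e^{izV})|\le C/R$.

*The gradient.* By (4.4),

$$
S|\nabla\Lambda_J|^2\le\Gamma:=S\sum_jg(x_j)=\frac c{2R}+\frac c{2\pi}\int g'(\nu)\,aq(\nu)\,d\nu .
$$

The points are ordered. So $aq(\nu)>r+a/2$ forces $\xi_k>r$ for $k=\lfloor(\nu-r)/a\rfloor$, and $aq(\nu)<-r-a/2$ forces $\xi_k<-r$ for $k=\lfloor(\nu+r)/a\rfloor+1$. By (3.4), it follows that $\mathbf Ee^{sa|q(\nu)|}\le Ce^{Cs^2}$ for $s\ge0$. Since $\int|g'|=2/R^2$, Jensen's inequality yields

$$
\mathbf Ee^{s\Gamma}\le C\exp\big(cs/2R+Cs^2/R^4\big).
$$

Now apply (3.3) to the four functions $\pm2\lambda\operatorname{Re}\Lambda_J$ and $\pm2\lambda\operatorname{Im}\Lambda_J$, using the last bound with $s=8\lambda^2$. Add the bound for the mean, and let $J\to\infty$ by Fatou's lemma. The result is

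$$
\mathbf E\,e^{\lambda|Y(z)|}\le K\exp K\Big(\frac{\lambda^2}R+\frac{\lambda^4}{R^4}\Big),\qquad\lambda\ge0,\quad R=\operatorname{Im}z\ge R_0, \tag{4.5}
$$

with a constant $K=K(c,R_0,V_0)$.

Taking $\lambda=\sqrt R$ gives $\mathbf E|Y(z)|^2\le C/R$. Fix a sector $\epsilon\le\arg z\le\pi-\epsilon$. By subharmonicity, the maximum of $|Y|^2$ over the part $2^k\le|z|\le2^{k+1}$ of the sector has expectation $O(2^{-k})$. These bounds are summable. Hence, almost surely,

$$
Y(z)\to0\quad\text{as }z\to\infty\text{ along every ray }0<\arg z<\pi . \tag{4.6}
$$

## 5. Completeness

Proposition 1 will embed $\mathcal F$ in $L^2(\mathbf P)$. To see that the embedding is onto, we need the polynomials in the values $b(u)$ to be dense. A one-point moment criterion cannot give this from (4.5): for Gaussian $Y$ the variable $|e^{Y(z)}|^2$ is lognormal, and its moment problem is indeterminate. We use analyticity in $z$ instead.

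In this section $Y$ is *any* random holomorphic function in the upper half-plane that satisfies (4.5) with $R_0=1/2$. All random variables are functions of $Y$. Let $\mathcal A$ be the algebra of polynomials in the variables $e^{Y(z)}$, $\operatorname{Im}z\ge1$, and their conjugates.

Fix $1<p<\infty$, with conjugate exponent $p'$. Let $\mathcal N$ be the set of $F$ that belong to $L^s$ for some $s>p'$ and satisfy $\mathbf E[FZ]=0$ for all $Z\in\mathcal A$. We shall show that $\mathcal N=0$.

Let $\mathfrak M$ be the set of variables $Z$ that have all moments and satisfy $\mathbf E[FZ]=0$ for all $F\in\mathcal N$. It contains $\mathcal A$ and is closed under conjugation. Hölder's inequality gives $\mathcal A\mathcal N\subset\mathcal N$, and this in turn gives $\mathfrak M\mathcal N\subset\mathcal N$. So $\mathfrak M$ is an algebra. Summing the exponential series, we find that

$$
Z\in\mathfrak M\ \text{ and }\ \mathbf Ee^{\lambda|Z|}<\infty\text{ for all }\lambda\quad\Longrightarrow\quad e^Z\in\mathfrak M . \tag{5.1}
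$$

By (4.5), $Y$ is a bounded holomorphic function for $R>1/2$ with values in any $L^s$, $s<\infty$. For $F\in\mathcal N$ put $G_F(z)=\mathbf E[FY(z)]$. Call $\delta>0$ a *decay rate* if, for every $F\in\mathcal N$,

$$
|G_F(z)|\le C_F\,e^{-\delta R}\qquad\text{in the half-plane }R\ge1 .
$$

**Step 1. A decay rate exists.** For an integer $m\ge1$, differentiation in $Y$ verifies the identity

$$
Y+\sum_{k=1}^{m-1}\frac{(1-e^Y)^k}{k}=\int_0^Y(1-e^w)^{m-1}dw .
$$

The sum on the left belongs to $\mathcal A$. The right side is bounded in modulus by $|Y|^me^{m|Y|}\le e^{-m}e^{2m|Y|}$. By (4.5), its $L^p$ norm is at most

$$
K^{1/p}\exp\big(-m+4Kp\,m^2/R+16Kp^3m^4/R^4\big).
$$

For large $R$ choose $m=\lfloor R/(8Kp)\rfloor$. The bound becomes $Ce^{-m/2}$. Thus $1/(16Kp)$ is a decay rate.

**Step 2. If $\delta$ is a decay rate, so is $4\delta/3$.** Choose $\chi\in C_c^\infty(-\delta,\delta)$ equal to $1$ on $[-3\delta/4,3\delta/4]$. Let $\varphi(\nu)=\frac1{2\pi}\int\chi(\kappa)e^{i\kappa\nu}d\kappa$. Split $Y$ into low and high frequencies:

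$$
Y_<(z)=\int_{\mathbb R}\varphi(\nu)Y(z-\nu)\,d\nu,\qquad Y_>=Y-Y_< .
$$

By Jensen's inequality, both parts have exponential moments of every order, bounded uniformly for $R\ge1$.

The function $\varphi$ is entire, and $|\varphi(\nu-iT)|\le Ce^{\delta'T}/(1+\nu^2)$ for $T\ge0$, with some $\delta'<\delta$. Shifting the contour, we get

$$
\mathbf E[FY_<(z)]=\int_{\mathbb R}\varphi(\nu-iT)\,G_F(z-\nu+iT)\,d\nu=O\big(e^{(\delta'-\delta)T}\big).
$$

Letting $T\to\infty$ shows that $Y_<(z)\in\mathfrak M$. By (5.1), $e^{Y_>}=e^Ye^{-Y_<}$ belongs to $\mathfrak M$ too. Consequently

$$
G_F(z)=\mathbf E\big[F\,(1+Y_>(z)-e^{Y_>(z)})\big]. \tag{5.2}
$$

By the Poisson formula, $Y_>$ on the line $\operatorname{Im}z=R$ is the convolution of $Y$ on the line $\operatorname{Im}z=1$ with a kernel $\mu_R$, where

$$
\hat\mu_R(\kappa)=(1-\chi(\kappa))\,e^{-(R-1)|\kappa|}.
$$

For $R\ge2$,

$$
\|\mu_R\|_1\le C\big(\|\hat\mu_R\|_2+\|\hat\mu_R'\|_2\big)\le CRe^{-3\delta R/4}.
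$$

By Minkowski's inequality, a bound of the same form holds for $\|Y_>(z)\|_{4p}$. Since $|1+w-e^w|\le|w|^2e^{|w|}$, formula (5.2) gives

$$
|G_F(z)|\le\|F\|_{p'}\,\|Y_>\|_{4p}^2\,\big\|e^{|Y_>|}\big\|_{2p}\le C_FR^2e^{-3\delta R/2}.
$$

This proves the claim.

**Step 3. Conclusion.** By Steps 1 and 2, every $\delta>0$ is a decay rate. The Phragmén–Lindelöf principle, applied to the bounded function $e^{-i\delta z}G_F(z)$, gives

$$
|G_F(z)|\le e^{-\delta(R-1)}\sup_{\operatorname{Im}w=1}|G_F(w)|\qquad\text{for all }\delta>0 .
$$

So $G_F=0$, which means that $Y(z)\in\mathfrak M$ for $R\ge1$. By (5.1), each $F\in\mathcal N$ annihilates all the variables $\exp\big(i\operatorname{Re}\sum_\alpha\lambda_\alpha Y(z_\alpha)\big)$, $\lambda_\alpha\in\mathbb C$. Its conditional expectation given finitely many of these values of $Y$ is therefore zero. Countably many of the values determine $Y$, so $F=0$.

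Since $p$ was arbitrary, no nonzero element of any $L^s$, $s>1$, annihilates $\mathcal A$. By duality, $\mathcal A$ is dense in every $L^p$, $p<\infty$. The same conclusion can be applied to the average of two laws, with $F$ the difference of their densities. We have proved both parts of the following statement.

**Proposition 2.** *Under the hypothesis (4.5), the algebra $\mathcal A$ is dense in $L^p$ for $1\le p<\infty$. Two laws of $Y$ that satisfy (4.5) and give the same expectations on $\mathcal A$ are equal.*

For the measure $\mathbf P$, the function $Y$ determines $b$, hence its zeros, hence the sequence $x$. So the algebra $\mathcal P$ of polynomials in the values $b(u)$, $u\in\mathbb C$, is dense in $L^p(\mathcal X,\mathbf P)$ for all $p<\infty$.

## 6. Separation of variables

### 6.1 The $x$-representation

Let $\mathcal D$ be the span of the vectors $|\vec v\rangle$. It is dense in $\mathcal F$, by (2.5) and the theorem of Dorlas. Put

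$$
U\,B(v_1)\cdots B(v_m)|0\rangle=b(v_1)\cdots b(v_m).
$$

By Proposition 1 and the relation $B(u)^*=B(\bar u)$, this map preserves scalar products. Its range $\mathcal P$ is dense. So it extends to a unitary operator $U:\mathcal F\to L^2(\mathcal X,\mathbf P)$.

Let $\hat b(u)$ be multiplication by $b(u)$ on its maximal domain. Bounded functions form a core for it. Each bounded function is an $L^4$ limit of elements of $\mathcal P$, and $\|b(u)F\|_2\le\|b(u)\|_4\|F\|_4$. Hence $\mathcal P$ is a core too, and the closure of $B(u)|_{\mathcal D}$ is $U^{-1}\hat b(u)U$. The closure on $\mathcal F_{\rm fin}$ is the same, because

$$
B(u)|_{\mathcal D}\subset B(u)|_{\mathcal F_{\rm fin}}\subset\big(B(\bar u)|_{\mathcal D}\big)^*=U^{-1}\hat b(u)U .
$$

The values of $b$ at rational points determine $x$. The operators $\hat b(u)$, $u\in\mathbb R$, therefore generate the maximal abelian algebra $L^\infty(\mathcal X,\mathbf P)$.

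### 6.2 Separated equations

Let $\mathcal D_0$ be the span of the vectors $|\vec v\rangle$ with distinct $v_\beta$. It contains all the $\Phi_Q$. Take $\Phi\in\mathcal D_0$ and put $F=U\Phi$. Since $b(v)$ is affine in each $x_j$, the function $F$ is a polynomial in each $x_j$. The shifts $Z_j^\pm F=F(\dots,x_j\pm ic,\dots)$ therefore make sense. On $\prod_\beta b(v_\beta)$ they act as multiplication by $\prod_\beta f(x_j,v_\beta)$ and by $\prod_\beta f(v_\beta,x_j)$, respectively.

Apply $U$ to (2.3). For each $x$ the right sides are entire in $u$, because the poles at $u=v_\beta$ cancel. Versions of $UA(u)\Phi$ and $UD(u)\Phi$ that are continuous in $u$ are unique up to a null set. So we may substitute $u=x_j$. This is the ordering "$x$ to the left" of [1]. The terms containing $b(u)$ disappear, and we get

$$
UA(u)\Phi\big|_{u=x_j}=e^{-ix_jV/2}Z_j^+F,\qquad UD(u)\Phi\big|_{u=x_j}=e^{ix_jV/2}Z_j^-F .
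$$

In particular, $Z_j^\pm F$ does not depend on how $\Phi$ is written as a linear combination. Adding the two formulas, we see that $T(u)=(Ut(u)\Phi)(x)$ satisfies

$$
T(x_j)=e^{-ix_jV/2}Z_j^+F+e^{ix_jV/2}Z_j^-F,\qquad j\in\mathbb Z . \tag{6.1}
$$

These relations lose no information. By (2.3), (4.3) and (4.6), for almost every $x$ the function $T$ is entire of finite order, and

$$
\frac{T(u)}{2\cos(uV/2)}\to F(x)\qquad\text{as }u\to\infty\text{ along every nonreal ray}. \tag{6.2}
$$

Suppose that $\tilde T$ is another entire function of finite order with the properties (6.1) and (6.2). Then $(T-\tilde T)/b$ is entire and of finite order. By (4.6), it tends to zero on every nonreal ray. The Phragmén–Lindelöf principle in narrow sectors shows that it is bounded, and so it vanishes.

Finally, (2.5) gives $U\Phi_Q=\prod_\alpha b(k_\alpha)$. By (4.1), this product over the Bethe roots is also a product over the $x_j$. We have obtained the main result.

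**Theorem 1.** *Let $c>0$ and $V>0$, and let $\mathbf P$ be the determinantal measure with kernel (3.5). There is a unitary operator $U:\mathcal F\to L^2(\mathcal X,\mathbf P)$ with $U|0\rangle=1$ and the following properties.*

1. *For every $u\in\mathbb C$, it transforms the closure of $B(u)|_{\mathcal F_{\rm fin}}$ into multiplication by the function $b(u)$ of (4.1). For real $u$, the operators $B(u)$ are essentially self-adjoint, their closures commute strongly, and their joint spectrum is simple.*

2. *On $\mathcal D_0$, the transfer matrix satisfies the separated relations (6.1). Among entire functions of finite order, it is determined by these relations and the asymptotics (6.2).*

3. *For every admissible $Q$ of degree $M$,*

$$
(U\Phi_Q)(x)=V^M\,Q(x_0)\prod_{j\ne0}\frac{Q(x_j)}{(aj)^M}. \tag{6.3}
$$

*Each factor in (6.3) solves the separated equation (2.2). These products form an orthogonal basis of $L^2(\mathcal X,\mathbf P)$.*

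For example, (2.4) with $m=2$ gives

$$
\mathbf E\,b(u)b(v)=4\sin\frac{uV}2\sin\frac{vV}2+2c\,\frac{\sin((u-v)V/2)}{u-v}.
$$

The one-particle plane waves become the values $b(aj)$, and $\mathbf E\,b(aj)b(ak)=cV\delta_{jk}$.

The theorem also shows that the asymptotics $x_j=2\pi j/V+O(1/j)$, quoted in [1], does not hold on the quantum spectrum. The deviations $x_j-2\pi j/V$ all have the same continuous law.

## 7. Infinite volume limit

Keep $c$ fixed, let $V\to\infty$, and write $Y_V$ for the function (4.3). The estimate (4.5) is uniform for $V\ge1$. So the laws of $Y_V$ are tight in the space of holomorphic functions in the upper half-plane. Every limit point satisfies (4.5), and expectations of elements of $\mathcal A$ pass to the limit.

Compute these expectations from (2.4), first for distinct points. Only one term survives, namely the one with $\varepsilon=-1$ in the upper half-plane and $\varepsilon=1$ in the lower. Every limit point $Y$ therefore satisfies

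$$
\mathbf E\prod_\alpha e^{Y(z_\alpha)}\prod_\beta\overline{e^{Y(w_\beta)}}=\prod_{\alpha,\beta}f(z_\alpha,\bar w_\beta). \tag{7.1}
$$

Coinciding points follow by continuity.

Let $Y_\infty$ be the centered Gaussian holomorphic function with $\mathbf EY_\infty(z)Y_\infty(w)=0$ and

$$
\mathbf E\,Y_\infty(z)\overline{Y_\infty(w)}=\int_0^\infty e^{i\kappa(z-\bar w)}\,\frac{1-e^{-c\kappa}}\kappa\,d\kappa=\log f(z,\bar w).
$$

It satisfies (7.1). It also satisfies (4.5), since $\mathbf E|Y_\infty(z)|^2\le c/2R$. By Proposition 2, its law is the only limit point. Moreover, $Y_\infty$ has the law of the Cauchy integral (4.4) of the real centered Gaussian field $q$ with covariance

$$
\mathbf E\,q(\mu)q(\nu)=\frac1{4\pi^2}\int_{\mathbb R}e^{i\kappa(\mu-\nu)}\frac{1-e^{-c|\kappa|}}{|\kappa|}\,d\kappa=\frac1{4\pi^2}\ln\Big(1+\frac{c^2}{(\mu-\nu)^2}\Big). \tag{7.2}
$$

This proves the following statement.

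**Theorem 2.** *As $V\to\infty$, the function $ie^{izV/2}b(z)$, $\operatorname{Im}z>0$, converges in law and with all moments to $\exp\big(-\int q(\nu)\,d\nu/(z-\nu)\big)$, where $q$ is the Gaussian field (7.2).*

The covariance (7.2) is exactly that of Sklyanin's measure [1, 7], which is thus the limit of the finite volume spectral measures. Gaussian behavior of Dyson's model in this regime is not new in itself. Duits and Johansson [21] proved central limit theorems at this scale, and the logarithm in (7.2) can be read off from the number variance in [9].

## 8. Discussion

For NLS on a circle, the recipe of [1] has now been carried out in full. The zeros of $B(u)$ are a complete set of commuting self-adjoint operators, their spectral measure is explicit, and the eigenvectors factorize. Read in the opposite direction, Theorem 1 supplies Johansson's process with an orthogonal basis of products of characteristic functions, labelled by the solutions of the Lieb–Liniger equations.

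The completeness of the Bethe vectors in $\mathcal F$ was taken from [13] and is not reproved here. The sign of $c$ matters, since $c/V$ is a variance, and we make no claim about the attractive case.

Two further problems suggest themselves. The first is the Bose gas between reflecting walls, for which the half-line processes of [9] are natural candidates for the measure. The second is to give a rigorous meaning to the sinh-Gordon measure of [8]. Proposition 2 uses nothing about the model except the estimate (4.5), so it may be useful in other cases as well.
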